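\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{{\bf R}}
\newcommand{\D}{{\cal D}}
\newcommand{\C}{{\cal C}}
\newcommand{\N}{{\cal N}}
\newcommand{\T}{{\cal T}}
\newcommand{\F}{{\cal F}}
\newcommand{\E}{{\cal E}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\rd}{{\rm d}}

\title{The ground state energy of bulk matter\\ in a super-strong magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground state energy of $K$ nuclei of charge $Z$ and $KZ$
Pauli electrons in a constant magnetic field $B\gg Z^3$, minimized over the
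nuclear positions. The error per nucleus is $o(Z^{9/5}B^{2/5})$, uniformly
in $K$ and $Z$. In the thermodynamic limit the energy per nucleus is
$-(e_*+o(1))Z^{9/5}B^{2/5}$ with a universal constant $e_*>0$. This proves
the law predicted in the early 1970's for the surface of a neutron star,
and it identifies the constant. The passage from molecules to bulk matter
takes place at $K\sim (B/Z^3)^{1/5}$. In the limiting theory the electrons
are one dimensional quantum particles on the field lines, and the nuclei
form a classical jellium in the electron cloud.
\end{abstract}

\section{Introduction}

\subsection{Matter in a strong magnetic field}

Let $\D=\boldsymbol\sigma\cdot(-i\nabla+{\bf A})$ with
${\bf A}=\frac B2(-x_2,x_1,0)$. For integers $K,Z\ge1$ and $N=KZ$ consider
\begin{equation}\label{H}
 H=\sum_{i=1}^N\D_i^2-\sum_{i,k}\frac{Z}{|x_i-R_k|}
 +\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac{Z^2}{|R_k-R_l|}
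\end{equation}
on $\bigwedge^NL^2(\R^3,{\bf C}^2)$. Let $E(K,Z,B)$ be the bottom of its
spectrum, minimized over $R_1,\dots,R_K\in\R^3$.

The basic apriori tool for this problem is the magnetic Lieb-Thirring
inequality of Lieb, Solovej and Yngvason \cite{LSY2}. For $U\ge0$ the
negative eigenvalues $e_j$ of $\D^2-U$ satisfy
\begin{equation}\label{MLT}
 \sum_j|e_j|\le cB\int U^{3/2}+c\int U^{5/2}.
\end{equation}
Erd\H os and Solovej \cite{ES1,ES2} showed that the linear growth in the
field strength persists for non-homogeneous fields. Their stated motivation
includes neutron stars and the {\it super-strong regime}, $B\gtrsim Z^3$.

In this regime (\ref{MLT}) leads to $E\ge-cKZ^{9/5}B^{2/5}$. For a single
atom this is far from the truth, since its energy grows only as $(\log B)^2$.
The surface of a neutron star, however, is expected to consist of condensed
matter. We prove that for bulk matter the power $B^{2/5}$ is
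correct, and we find the exact coefficient. The field is constant
throughout this paper.

\subsection{Short history of the problem}

Ruderman \cite{Ru} and Kadomtsev and Kudryavtsev \cite{KK} predicted that
atoms in such fields condense into chains and solids with an energy of
order $Z^{9/5}B^{2/5}$ per nucleus. The binding energy of a finite chain
was predicted to saturate at $K\sim(B/Z^3)^{1/5}$. These predictions rest on
model calculations and numerical work; see the review \cite{Lai}.

The closest rigorous results are those of Lieb, Solovej and Yngvason
\cite{LSY1,LSY2}, who treated a {\it fixed} number of nuclei as $Z\to\infty$.
For $B\ll Z^3$ a Thomas-Fermi theory applies and atoms do not bind to
leading order. For $B\gtrsim Z^3$ the energy is given by a density matrix
functional. For $B\gg Z^3$ it is of order $Z^3\log^2(B/Z^3)$, and binding
is a leading order effect. The limit $B\to\infty$ for an atom of fixed
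charge was found in \cite{BSY}. We are not aware of an asymptotic result
in the super-strong regime that is uniform in $K$.

The limits $B\to\infty$ and $K\to\infty$ do not commute, and three new
difficulties appear when $K$ is unrestricted. The arrangement of the nuclei
is unknown and it affects the leading term. The long range of the Coulomb
force has to be removed by screening, although the electron density cannot
vary quickly along the field. Finally, for fixed $Z$ the usual bound
$c\int\rho^{4/3}$ on the exchange-correlation energy is as large as the
main term.

We use several ideas of others. Families of one dimensional density
matrices come from \cite{LSY1}. Yukawa cutoffs were used in \cite{CLY}, and
the decomposition into balls goes back to \cite{FL}. The thermodynamic limit
of ordinary jellium is due to \cite{LN}. The use of optimality conditions
and mean value inequalities for jellium minimizers goes back to an argument
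of Lieb; see \cite{LRY}. Exchange bounds in the lowest Landau band, of a
different form from ours, were proved in \cite{LSY1,HS}.

\section{The energy for an arbitrary number of nuclei}

We write $x=(y,x_3)\in\R^2\times\R$. For a function $\rho\ge0$ on $\R^2$
or $\R^3$ put
$$
 \N(\rho):=\int(\rho+\rho^{5/3}).
$$
All densities below have $\N(\rho)<\infty$. A {\it configuration} $R$ is a
finite family of points in $\R^3$, and $|R|$ is their number. Its energy in
the background $\rho$ is
$$
 \C(R,\rho):=\sum_{k<l}\frac1{|R_k-R_l|}-\sum_k\int\frac{\rho(x)\,\rd x}{|x-R_k|}
 +\frac12\iint\frac{\rho(x)\rho(x')}{|x-x'|}\,\rd x\,\rd x'.
$$
For a density $\varrho$ on $\R^2$ with $m=\int\varrho>0$ let
\begin{equation}\label{W}
 W(\varrho):=\limsup_{n\to\infty}\ \frac mn\,\inf_{|R|=n}
 \C\big(R,\varrho\otimes\one_{[0,n/m]}\big),\qquad W(0):=0 .
\end{equation}
This is the energy per unit length of a neutral column of jellium with cross
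section $\varrho$. We will see that $-c\N(\varrho)\le W(\varrho)\le0$.

Let $\Gamma=(\Gamma_y)_{y\in\R^2}$ be a measurable family of operators on
$L^2(\R)$ with $0\le\Gamma_y\le1$. Set
$$
 \rho_\Gamma(y,s):=\frac{\Gamma_y(s,s)}{2\pi},\qquad |\Gamma|:=\int\rho_\Gamma,
 \qquad \T(\Gamma):=\frac1{2\pi}\int\Tr(-\partial_s^2\,\Gamma_y)\,\rd y .
$$
We consider only families with $|\Gamma|+\T(\Gamma)<\infty$, and we define
\begin{equation}\label{F}
 \F(\Gamma):=\T(\Gamma)+\int_\R W\big(\rho_\Gamma(\cdot,s)\big)\,\rd s,\qquad
 \E(\tau):=\inf_{|\Gamma|\le\tau}\F(\Gamma).
\end{equation}
This variational problem contains no physical parameter.

\begin{theorem}[Uniform energy asymptotics]\label{main}
Let $\lambda:=(B/Z^3)^{1/5}$. Then
$$
 \lim_{\lambda\to\infty}\ \sup_{K,Z\ge1}\
 \left|\frac{E(K,Z,B)}{K\,Z^{9/5}B^{2/5}}-\frac{\E(K/\lambda)}{K/\lambda}\right|=0 .
$$
\end{theorem}

\begin{theorem}[The limiting functional]\label{limit}
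Let $e_*:=-\inf_{\tau>0}\E(\tau)/\tau$. Then
$$
 0.34<e_*<0.93,\qquad \lim_{\tau\to\infty}\frac{\E(\tau)}\tau=-e_*,\qquad
 \lim_{\tau\to0}\frac{\E(\tau)}\tau=0 .
$$
\end{theorem}

Moving two clusters apart by a magnetic translation shows that $E$ is
subadditive in $K$. Hence the energy per nucleus in bulk,
$e(Z,B):=\lim_{K\to\infty}E(K,Z,B)/K$, exists. The two theorems give at once:

\begin{corollary}[The $B^{2/5}$ law]
As $B/Z^3\to\infty$, uniformly in $Z\ge1$,
$$
 e(Z,B)=-(e_*+o(1))\,Z^{9/5}B^{2/5}.
$$
In this limit $E(K,Z,B)/(Ke(Z,B))$ tends to $1$ if $K/\lambda\to\infty$, and
to $0$ if $K/\lambda\to0$. In particular the cohesive energy
$E(1,Z,B)-e(Z,B)$ is asymptotic to $e_*Z^{9/5}B^{2/5}$.
\end{corollary}

{\it Remarks.} (i) The charge $Z$ need not be large. Hydrogen is included,
and it has the same constant $e_*$ as heavy elements.

(ii) The usual model of a lattice of nuclei in a uniform electron gas
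\cite{Lai} is one trial state in (\ref{F}). It gives the bound $0.34$. The
kinetic energy in (\ref{F}) is not semiclassical, and it can lie below the
Thomas-Fermi expression; see \cite{RS} for the sharp comparison.

(iii) We obtain neither a rate of convergence nor a closed formula for
$e_*$, and we make no claim about crystalline order.

\medskip
{\it Convention.} The letter $c$ denotes positive universal constants.
Constants $C$ may depend on the parameters $\delta,\mu$ introduced below,
and constants $C_\delta$ depend on $\delta$ only.

\section{Organization of the proof of Theorem \ref{main}}

From now on lengths are measured in units of $Z^{1/5}B^{-2/5}$ and energies
in units of $Z^{9/5}B^{2/5}$. Then
$$
 H=\frac{\lambda^2}Z\sum_i\D_i^2+V,
$$
where the field has strength $b:=Z\lambda$, and $V$ is the Coulomb energy of
charges $1$ at the $R_k$ and $-1/Z$ at the $x_i$. Let $E$ be the ground state
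energy in these units. We assume $\lambda\ge1$. Given a small $\delta>0$,
we have to show that
\begin{equation}\label{goal}
 |E-\lambda\,\E(K/\lambda)|\le c\delta K\qquad\mbox{for }\lambda\ge\lambda_0(\delta).
\end{equation}
The nuclei will be a distance of order one apart, while each electron is
spread over a length of order $\lambda$ along the field. The nuclei
therefore see a background that is locally independent of $x_3$.

\subsection{Apriori estimates}

For an even kernel $v$ let
$D_v(\sigma):=\frac12\iint v(x-x')\,\rd\sigma(x)\rd\sigma(x')$. Let $\C_v$ and
$V_v$ denote $\C$ and $V$ with $|x|^{-1}$ replaced by $v$. All these
interactions will be nonnegative. We write $Y_\mu(x):=e^{-\mu|x|}/|x|$.

A {\it fractional configuration} $\nu$ consists of finitely many points $R_k$
with weights $t_k\in[0,1]$, together with a density $f\ge0$. We regard it
as a measure, of total mass $|\nu|$, and we put
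$$
 \C_v(\nu,\rho):=\sum_{k<l}t_kt_l\,v(R_k-R_l)+\sum_kt_k\,v*(f-\rho)(R_k)+D_v(f-\rho).
$$
For bounded $v$ this equals $D_v(\nu-\rho)-\frac12v(0)\sum_kt_k^2$.
The next two lemmas are proved in the Appendix.

\begin{lemma}[Rounding]\label{round}
For every fractional configuration $\nu$ and $a\ge0$ there is a configuration
$R$ with $|R|\le\lceil|\nu|\rceil$ and
$\C_v(R,\rho)+a|R|\le\C_v(\nu,\rho)+a|\nu|$.
\end{lemma}

Surplus nuclei can be sent to infinity, so $|R|=n$ may be replaced by
$|R|\le n$ in (\ref{W}). In particular $W\le0$.

For a normalized state $\Psi$ with one-body density matrix $\gamma$ we write
$\rho=Z^{-1}\rho_\gamma$ for the charge density, so that $\int\rho=K$, and
$T=\lambda^2Z^{-1}\Tr\D^2\gamma$ for the kinetic energy.

\begin{lemma}[Short range part]\label{short}
Let $h$ be a radial nonincreasing probability density and
$v=|x|^{-1}-h*|x|^{-1}$. If $|R|=K$, then $\C_v(R,\rho)$ is at least
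$$
 -c\,K^{2/5}\|\rho\|_{5/3}\int|x|^{1/5}h(x)\,\rd x .
$$
The same bound holds for $\langle\Psi,V_v\Psi\rangle$, with $\rho$ the charge
density of $\Psi$.
\end{lemma}

The choice $h=a^2Y_a/4\pi$ gives $v=Y_a$. For $0\le\mu\le a$ the kernel
$Y_\mu-Y_a$ is of positive type and equals $a-\mu$ at the origin. Hence
\begin{equation}\label{stab}
 \C_{Y_\mu}(R,\rho)\ge-ca^{-1/5}|R|^{2/5}\|\rho\|_{5/3}-\tfrac12a|R| ,
\end{equation}
and likewise $\langle\Psi,V\Psi\rangle\ge-cK^{2/5}\|\rho\|_{5/3}-K$.
By (\ref{MLT}), $\int U\rho\le T+c\int(U^{3/2}+U^{5/2})$. Taking for $U$ a
small multiple of $\rho^{2/3}$ we get $\N(\rho)\le c(K+T)$. Therefore
$E\ge-cK$, and
\begin{equation}\label{apriori}
 \langle\Psi,H\Psi\rangle\le K\quad\Longrightarrow\quad T+\N(\rho)\le cK .
\end{equation}

The limiting functional obeys similar bounds. The one dimensional
Lieb-Thirring inequality $\Tr(-\partial_s^2\Gamma_y)\ge\int\Gamma_y(s,s)^3\rd s$
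of \cite{EF} and the Schwarz inequality give
\begin{equation}\label{1d}
 4\pi^2\!\int\rho_\Gamma^3\le\T(\Gamma),\qquad
 \N(\rho_\Gamma)+\|\partial_s\rho_\Gamma\|_1\le c\,(|\Gamma|+\T(\Gamma)).
\end{equation}
By (\ref{stab}), $W(\varrho)\ge-cm^{2/5}\|\varrho\|_{5/3}-m/2$ with
$m=\int\varrho$. With H\"older's inequality we obtain
\begin{equation}\label{apriori2}
 |\Gamma|\le\tau,\quad\F(\Gamma)\le\tau\quad\Longrightarrow\quad\T(\Gamma)\le c\tau .
\end{equation}

\subsection{An auxiliary jellium}

Let $M:=\delta^{-5}$, $g(x):=\frac{M^3}{8\pi}e^{-M|x|}$ and $0<\mu\le\delta/4$.
We split
\begin{equation}\label{split}
 |x|^{-1}=v+w+u,\qquad v:=|x|^{-1}-g*g*|x|^{-1},\qquad w:=g*g*Y_\mu .
\end{equation}
Lemma \ref{short} applies to $v$, with $\int|x|^{1/5}g*g\le c\delta$. The
kernel $u=g*g*(|x|^{-1}-Y_\mu)$ is of positive type and $u(0)\le\mu$. The
main part satisfies
$$
 w>0,\qquad w+|\nabla w|\le Ce^{-\mu|x|},\qquad
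 \widehat w(k)=\frac{4\pi}{(k^2+\mu^2)(1+k^2/M^2)^4}.
$$
Both bounds in (\ref{goal}) will be obtained by comparison with
$$
 I(\rho):=\inf_R\big\{\C_w(R,\rho)+\delta|R|\big\}.
$$
By Lemma \ref{round} fractional configurations may be used in this infimum.
From (\ref{split}) we get
\begin{equation}\label{A}
 \C(R,\rho)\ge\C_w(R,\rho)-c\delta\big(|R|+\N(\rho)\big)
 \ge I(\rho)-c\delta\big(|R|+\N(\rho)\big).
\end{equation}

Let $\|\sigma\|_\flat:=\sup\{\int\psi\,\rd\sigma:\|\psi\|_\infty+\|\nabla\psi\|_\infty\le1\}$,
and let $\|\partial_3\rho\|_1$ denote the total variation of $\partial_3\rho$.
The proof rests on the following three estimates.

\begin{proposition}[Localization]\label{loc}
For every density $\varrho$ on $\R^2$ the limit
$I_\infty(\varrho):=\lim_{P\to\infty}P^{-1}I(\varrho\otimes\one_{[0,P]})$ exists.
For every $\e>0$ there is a constant $C'=C'(\e,\delta,\mu)$ such that, for all
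densities $\rho,\rho'$ on $\R^3$,
\begin{align}
 |I(\rho)-I(\rho')|&\le\e\big(\N(\rho)+\N(\rho')\big)+C'\|\rho-\rho'\|_\flat,\label{cont}\\
 \Big|I(\rho)-\int I_\infty(\rho(\cdot,z))\,\rd z\Big|&\le\e\N(\rho)+C'\|\partial_3\rho\|_1.\label{hom}
\end{align}
\end{proposition}

\begin{proposition}[Screening]\label{screen}
One can choose $\mu=\mu(\delta)$ and an exponentially decaying probability
density $G$ on $\R^3$ with the following property. For every $\rho$ there is
a fractional configuration $\nu$ with $|\nu|=\int\rho$ and
\begin{equation}\label{B}
 \C(\nu,G*\rho)\le I(\rho)+2\delta\N(\rho)+C\|\partial_3\rho\|_1 .
\end{equation}
\end{proposition}

\begin{lemma}[Exchange energy]\label{exch}
Suppose that $T+\N(\rho)\le cK$ for the state $\Psi$. If $\lambda$ is large,
depending only on $\delta$ and $\mu$, then
$$
 Z^{-2}\Big\langle\Psi,\sum_{i<j}w(x_i-x_j)\Psi\Big\rangle\ge D_w(\rho)-\delta K .
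$$
\end{lemma}

The convolution in (\ref{B}) is harmless, because averaging a density matrix
over translations preserves both the Pauli principle and the kinetic energy.
The propositions are proved in Sections \ref{s:loc} and \ref{s:screen}, and
the lemma in the Appendix. We prove (\ref{goal}) in Sections \ref{s:low} and
\ref{s:up}, and Theorem \ref{limit} in Section \ref{s:lim}.

\section{Localization}\label{s:loc}

In this section we prove Proposition \ref{loc}. We begin with two preparations.

{\it Minimizers.} Deleting a nucleus with $w*\rho(R_k)<\delta$ lowers the
energy. The other nuclei lie in a compact set, where their repulsion grows
quadratically with their number. So $I(\rho)$ has a minimizing configuration
$\nu$. Since no nucleus can be deleted with a gain,
$$
 w*\rho(R_k)\ge w*\nu(R_k)-w(0)+\delta\ge C^{-1}\,w*\nu(R_k).
$$
If a unit cube $q$ contains $R_k$, then $w*\nu(R_k)\ge C^{-1}\nu(q)$. Thus, for
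every unit cube,
\begin{equation}\label{count}
 \nu(q)\le C\int_q e^{-\mu|\cdot|}*\rho .
\end{equation}
In particular $|\nu|\le C\int\rho$. Since $I(\rho)\le0$, it follows that
\begin{equation}\label{size}
 |\nu|+D_w(\nu-\rho)+|I(\rho)|\le C\int\rho .
\end{equation}

{\it Cutoff functions.} We have $2D_w(\sigma)=\sup_\psi(\int\psi\,\rd\sigma)^2/Q(\psi)$,
where
$$
 Q(\psi)=(2\pi)^{-3}\int|\widehat\psi|^2/\widehat w=\sum_{|\alpha|\le5}a_\alpha\|\partial^\alpha\psi\|_2^2
$$
and all $a_\alpha$ are positive. Let $0\le\theta_j\le1$ have disjoint supports,
and let their derivatives of order $1$ to $5$ be bounded by $c/L$, $L\ge1$.
By the Leibniz rule, $\sum_jQ(\theta_j\psi)\le(1+C/L)Q(\psi)$ and
$Q(\sum_j\theta_j\psi_j)\le(1+C/L)\sum_jQ(\psi_j)$. By duality,
\begin{equation}\label{ims}
 D_w\Big(\sum_j\theta_j\sigma_j\Big)\le\Big(1+\frac CL\Big)\sum_jD_w(\sigma_j),\qquad
 \sum_jD_w(\theta_j\sigma)\le\Big(1+\frac CL\Big)D_w(\sigma).
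\end{equation}

{\it Proof of (\ref{cont}).} Put $\N=\N(\rho)+\N(\rho')$. Divide space into
cubes of integer side $L$, and call a cube bad if $\rho+\rho'$ has mass
larger than $\Lambda$ in it. Let $S$ be the union of the bad cubes and their
neighbors. By H\"older's inequality, $|S|\le cL^5\Lambda^{-5/3}\N$. Let $\nu$
minimize $I(\rho)$. By (\ref{count}) and H\"older's inequality again,
$$
 \nu(S)+\int_S\rho'\le CL^2\Lambda^{-2/3}\N .
$$
Choose a cutoff $\theta$ as above, equal to $0$ on the bad cubes and to $1$
outside $S$. For $I(\rho')$ we use the fractional configuration
$\theta\nu+(1-\theta)\rho'$. Its net charge is
$\theta(\nu-\rho)+\theta(\rho-\rho')$. The potential $w*(\theta(\rho-\rho'))$ and
its gradient are bounded by $C\Lambda$, so
$D_w(\theta(\rho-\rho'))\le C\Lambda\|\rho-\rho'\|_\flat$. The self-energy term
changes by at most $w(0)\nu(S)$. Using (\ref{ims}), (\ref{size}) and the
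Schwarz inequality we find
$$
 I(\rho')\le I(\rho)+C\big(L^{-1}+L^2\Lambda^{-2/3}\big)\N+CL\Lambda\|\rho-\rho'\|_\flat .
$$
Choose first $L$ and then $\Lambda$ large, and interchange $\rho$ and $\rho'$.

{\it Proof of (\ref{hom}).} Let $P$ be large and let $\chi_z$ be the
characteristic function of $\{z\le x_3<z+P\}$. We claim that
\begin{equation}\label{slab}
 \Big|I(\rho)-\frac1P\int_\R I(\chi_z\rho)\,\rd z\Big|\le CP^{-1/2}\int\rho .
\end{equation}
Let $\theta_z(x)=\theta(x_3-z)$, where $\theta$ is supported in $(0,P)$, equals
$1$ on $[\sqrt P,P-\sqrt P]$ and has derivatives $O(P^{-1/2})$. The sums below
run over $z\in z_0+P{\bf Z}$, and $\Theta:=\sum_z\theta_z$.

Let $\nu$ minimize $I(\rho)$. We test $I(\chi_z\rho)$ with
$\theta_z\nu+(\chi_z-\theta_z)\rho$, whose net charge is $\theta_z(\nu-\rho)$.
By (\ref{ims}) and (\ref{size}),
$$
 \sum_zI(\chi_z\rho)\le I(\rho)+CP^{-1/2}\int\rho+C\int(1-\Theta)\,\rd(\nu+\rho).
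$$
The average of $1-\Theta$ over $z_0\in[0,P]$ is at most $2P^{-1/2}$. This gives
one half of (\ref{slab}).

Conversely, let $\nu_z$ minimize $I(\chi_z\rho)$, and test $I(\rho)$ with
$\sum_z\theta_z\nu_z+(1-\Theta)\rho$. The net charge is
$\sum_z\theta_z(\nu_z-\chi_z\rho)$, so
$$
 I(\rho)\le\sum_zI(\chi_z\rho)+CP^{-1/2}\int\rho
 +C\sum_z\int(1-\theta_z)\,\rd(\nu_z+\chi_z\rho).
$$
By (\ref{count}), the last integral is at most
$C\int\chi_z\rho\,\exp(-\frac\mu2{\rm dist}(x,\{\theta_z<1\}))$. The sum over $z$,
averaged over $z_0$, is therefore at most $CP^{-1/2}\int\rho$. This proves
(\ref{slab}).

Put $I_P(\varrho)=P^{-1}I(\varrho\otimes\one_{[0,P]})$. For $P'\ge P$, (\ref{slab})
applied to $\varrho\otimes\one_{[0,P']}$ and (\ref{size}) give
$|I_{P'}-I_P|\le C(P^{-1/2}+P/P')\int\varrho$. Hence $I_\infty$ exists and
$|I_P-I_\infty|\le CP^{-1/2}\int\varrho$. Finally
$$
 \frac1P\int\big\|\chi_z\rho-\rho(\cdot,z)\otimes\one_{[z,z+P]}\big\|_1\,\rd z
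 \le P\|\partial_3\rho\|_1 .
$$
So (\ref{hom}) follows from (\ref{slab}) and (\ref{cont}) by fixing a large $P$. \qed

\section{Screening}\label{s:screen}

A Yukawa potential is the Coulomb potential of a charge together with a
compensating cloud. We will realize this cloud physically, by spreading out
a small fraction $\eta$ of the electrons and adding nuclei. A small fraction
is enough because the potential of a long line charge diverges
logarithmically as $\mu\to0$.

\medskip
{\it Proof of Proposition \ref{screen}.} Let $\kappa$ be the probability measure
$\frac\mu2e^{-\mu|t|}\rd t$ on the $x_3$-axis, and $\rho_1:=g*\kappa*\rho$. We may
assume $\rho\ne0$. Then $\N(\rho_1)\le\N(\rho)$ and
\begin{equation}\label{loglip}
 |\nabla\log\rho_1|\le M,\qquad|\partial_3\log\rho_1|\le\mu .
\end{equation}
Let $R$ minimize $\C_{Y_\mu}(R,\rho_1)+\delta|R|$; it exists as in Section
\ref{s:loc}. If the points of any configuration $R'$ are displaced
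independently with law $g$, the expectation of $\C_{Y_\mu}(\cdot,\rho_1)$ is
$\C_w(R',\kappa*\rho)$. Hence
\begin{equation}\label{jit}
 \C_{Y_\mu}(R,\rho_1)+\delta|R|\le I(\kappa*\rho)\le0 .
\end{equation}
Together with (\ref{stab}) for $a=\delta$ this gives, uniformly in $\mu$,
\begin{equation}\label{Rsize}
 |R|+|\C_{Y_\mu}(R,\rho_1)|\le C_\delta\N(\rho).
\end{equation}

{\it Step 1. A pointwise bound.} Let $\sigma=R-\rho_1$ be the net charge and
$\varphi=Y_\mu*\sigma$. Let $\beta_a$ be the normalized characteristic function
of the ball of radius $a$, and $r:=2/\delta$. We claim that for any $\eta>0$,
and for $\mu$ small depending on $\delta$ and $\eta$,
\begin{equation}\label{point}
 \beta_r*\varphi\le\eta\,Y_\mu*\rho_1\qquad\mbox{on }\R^3 .
\end{equation}
Put $\varphi_k=\varphi-Y_\mu(\cdot-R_k)$. Moving or deleting the $k$-th nucleus
does not lower the energy, so
$$
 \varphi_k(R_k)=\min\varphi_k\le-\delta .
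$$
The mean of $Y_\mu$ over a sphere of radius $t$ about $x$ is at most
$\frac{\sinh\mu t}{\mu t}Y_\mu(x)$, with equality if $t\le|x|$. As $\mu r\le1/2$,
there is thus a number $p\in[1,2]$ with
$$
 0\le pY_\mu-\beta_{2r}*Y_\mu\le2|x|^{-1}\one_{|x|\le2r}.
$$
Let $\ell_k=\int_{|x-R_k|\le2r}\rho_1(x)|x-R_k|^{-1}\rd x$. Then
$$
 \beta_{2r}*\varphi_k(R_k)\le p\,\varphi_k(R_k)+2\ell_k\le\varphi_k(R_k)+2\ell_k .
$$
Now let $|x-R_k|\le r$. The function $\varphi_k-\varphi_k(R_k)$ is nonnegative, so
its mean over the ball of radius $r$ about $x$ is at most $16\ell_k$. Also
$\beta_r*Y_\mu\le3/(2r)\le\delta$. By (\ref{loglip}) we conclude that
$$
 \beta_r*\varphi(x)\le16\ell_k\le C_\delta\,\rho_1(x).
$$
On the other hand, integrating $Y_\mu$ only over $|y|\le1$,
$1\le|x_3|\le1/\mu$, we get from (\ref{loglip})
$$
 Y_\mu*\rho_1(x)\ge c\,e^{-M}\log(1/\mu)\,\rho_1(x).
$$
So for small $\mu$, (\ref{point}) holds on the balls $|x-R_k|\le r$. The
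difference of its two sides is continuous and vanishes at infinity. Outside
these balls it is a subsolution of $-\Delta+\mu^2$. The maximum principle
proves (\ref{point}).

{\it Step 2. The trial configuration.} Let $G_0:=\mu^2Y_\mu/4\pi$, a probability
density, and $\omega:=G_0*\beta_r*\sigma$. By (\ref{point}),
$f:=\eta\,G_0*\rho_1-\omega$ is nonnegative. Define
$$
 \nu:=\frac{R+f}{1+\eta},\qquad G:=\frac{g*\kappa+\eta\,G_0*g*\kappa}{1+\eta}.
$$
Then $\nu-G*\rho=(\sigma-\omega)/(1+\eta)$. This has total charge zero, so
$|\nu|=\int\rho$. Separating the Yukawa part of the interaction we find
$$
 (1+\eta)^2\,\C(\nu,G*\rho)=\C_{Y_\mu}(R,\rho_1)-\frac\mu2|R|
 +\frac1{2(2\pi)^3}\int q(k)\,|\widehat\sigma(k)|^2\,\rd k .
$$
Here, with $j:=1-\widehat\beta_r$,
$$
 q=\frac{4\pi}{k^2}\big(1-\widehat G_0\widehat\beta_r\big)^2-\frac{4\pi}{k^2+\mu^2}
 =4\pi\mu^2\,\frac{k^2(2j-1)+\mu^2j^2}{k^2(k^2+\mu^2)^2}.
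$$
Since $0\le j\le\min\{2,r^2k^2/10\}$, we have $q\le0$ for $|k|\le1/r$ and
$q\le c\mu^2|k|^{-4}$ otherwise. Thus $q\le C_\delta\mu^2(\widehat Y_\mu-\widehat Y_1)$.
By (\ref{stab}) and (\ref{Rsize}),
$$
 D_{Y_\mu-Y_1}(\sigma)\le\C_{Y_\mu}(R,\rho_1)-\C_{Y_1}(R,\rho_1)+\tfrac12|R|\le C_\delta\N(\rho).
$$
Using (\ref{jit}) and (\ref{Rsize}) once more, we obtain
$$
 \C(\nu,G*\rho)\le I(\kappa*\rho)+C_\delta(\eta+\mu^2)\N(\rho).
$$
Fix first $\eta$ and then $\mu$ so that (\ref{point}) holds and the last term
is at most $\delta\N(\rho)$. Since
$\|\kappa*\rho-\rho\|_1\le\mu^{-1}\|\partial_3\rho\|_1$, (\ref{B}) follows from
(\ref{cont}). \qed

\medskip
From now on $\mu=\mu(\delta)$. Let $G_\perp(y):=\int G(y,t)\,\rd t$.

\begin{corollary}\label{WI}
For every density $\varrho$ on $\R^2$,
$$
 W(\varrho)\ge I_\infty(\varrho)-c\delta\N(\varrho),\qquad
 W(G_\perp*\varrho)\le I_\infty(\varrho)+2\delta\N(\varrho).
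$$
\end{corollary}

{\it Proof.} The first inequality follows from (\ref{A}). For the second let
$m=\int\varrho$, $P=n/m$ and $\rho=\varrho\otimes\one_{[\sqrt P,P-\sqrt P]}$. Take
$\nu$ from Proposition \ref{screen}. The right side of (\ref{B}) is at most
$P(I_\infty(\varrho)+2\delta\N(\varrho))+o(P)$.

It remains to adjust the ends of the column. Put
$\bar\rho=(G_\perp*\varrho)\otimes\one_{[0,P]}$, and let $f_1$ be the part of $G*\rho$
outside $0\le x_3\le P$. Then $f_2:=\bar\rho-G*\rho+f_1\ge0$ and
$\int f_2=2m\sqrt P+\int f_1$. With $t=\int f_1/\int f_2$, the fractional
configuration $\nu+(1-t)f_2$ has mass $n$. Its net charge in the background
$\bar\rho$ is $\nu-G*\rho+(f_1-tf_2)$. As $G$ decays exponentially, $f_1-tf_2$ is
exponentially small in $\sqrt P$, in $L^1$ and in $L^{5/3}$. The same is then
true of the supremum of its potential, so it changes the energy by $o(1)$.
Lemma \ref{round} completes the proof. \qed

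\section{Proof of the lower bound}\label{s:low}

We have $\D^2=-\partial_3^2+\D_\perp^2$ and $\D_\perp^2\ge2b(1-\Pi)$, where $\Pi$
projects onto the lowest Landau band. Let $\pi_y\in L^2(\R^2,{\bf C}^2)$ be the
normalized coherent state in this band centered at $y$. It is a multiple of
the reproducing kernel, so
\begin{equation}\label{coh}
 \frac b{2\pi}\int|\pi_y\rangle\langle\pi_y|\,\rd y=\Pi,\qquad
 \frac b{2\pi}|\langle\pi_y,\phi\rangle|^2=|\Pi\phi(y)|^2,\qquad
 |\pi_y(y')|^2=\frac b{2\pi}e^{-b|y-y'|^2/2}.
\end{equation}
Put $\rho_\Gamma^\lambda(y,x_3):=\rho_\Gamma(y,x_3/\lambda)$. Suppose that
$|\Gamma|+\T(\Gamma)\le cK/\lambda$. Then (\ref{1d}) gives
$\N(\rho^\lambda_\Gamma)\le cK$ and $\|\partial_3\rho^\lambda_\Gamma\|_1\le cK/\lambda$.
By (\ref{hom}), for $\lambda\ge\lambda_0(\delta)$,
\begin{equation}\label{homG}
 \Big|I(\rho_\Gamma^\lambda)-\lambda\int I_\infty(\rho_\Gamma(\cdot,s))\,\rd s\Big|\le c\delta K .
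\end{equation}

Since $E\le0$, we can choose $R$ and $\Psi$ with
$\langle\Psi,H\Psi\rangle\le E+\delta K\le K$. Then (\ref{apriori}) applies. We split
$V=V_v+V_w+V_u$. Lemma \ref{short} gives $\langle\Psi,V_v\Psi\rangle\ge-c\delta K$,
and $V_u\ge-\mu K$ because $u$ is of positive type. With Lemma \ref{exch},
\begin{equation}\label{low1}
 E\ge T+\C_w(R,\rho)-c\delta K\ge T+I(\rho)-c\delta K .
\end{equation}

The partial expectation $\langle\pi_y|\gamma|\pi_y\rangle$ is an operator on
$L^2(\R)$ between $0$ and $1$. Define its dilation
$\Gamma_y(s,s'):=\lambda\langle\pi_y|\gamma|\pi_y\rangle(\lambda s,\lambda s')$.
By (\ref{coh}) and $b=Z\lambda$,
$$
 \rho_\Gamma^\lambda=Z^{-1}\rho_{\Pi\gamma\Pi},\qquad\lambda|\Gamma|\le K,\qquad
 \lambda\T(\Gamma)\le T .
$$
The gap above the lowest band gives $\Tr(1-\Pi)\gamma\le ZT/(2b\lambda^2)$. Hence
$$
 \|\rho-\rho_\Gamma^\lambda\|_1\le Z^{-1}\Tr|\gamma-\Pi\gamma\Pi|
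 \le2Z^{-1}\big(\Tr\gamma\ \Tr(1-\Pi)\gamma\big)^{1/2}\le cK/\lambda .
$$
By (\ref{cont}) we may replace $I(\rho)$ by $I(\rho_\Gamma^\lambda)$ in
(\ref{low1}), with an error $c\delta K$.

Let $\Gamma'_y:=\int G_\perp(y-y')\Gamma_{y'}\,\rd y'$. Then $0\le\Gamma'_y\le1$,
$|\Gamma'|=|\Gamma|$, $\T(\Gamma')=\T(\Gamma)$ and
$\rho_{\Gamma'}(\cdot,s)=G_\perp*\rho_\Gamma(\cdot,s)$. From (\ref{homG}) and
Corollary \ref{WI} we conclude that
$$
 E\ge\lambda\F(\Gamma')-c\delta K\ge\lambda\,\E(K/\lambda)-c\delta K .\qquad\qed
$$

\section{Proof of the upper bound}\label{s:up}

Let $\tau=K/\lambda$. Choose $\Gamma$ with $|\Gamma|\le\tau$ and
$\F(\Gamma)\le\E(\tau)+\delta\tau$. By (\ref{apriori2}), $\T(\Gamma)\le c\tau$. With
$\Gamma_y^\lambda(t,t'):=\lambda^{-1}\Gamma_y(t/\lambda,t'/\lambda)$ let
$$
 \gamma_0:=\frac b{2\pi}\int|\pi_y\rangle\langle\pi_y|\otimes\Gamma^\lambda_y\,\rd y .
$$
By (\ref{coh}), $0\le\gamma_0\le1$, $\Tr\gamma_0=Z\lambda|\Gamma|\le N$, and the kinetic
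energy of $\gamma_0$ is $\lambda\T(\Gamma)$. Its charge density $\rho_0$ is the
convolution of $\rho_\Gamma^\lambda$, in $y$, with the Gaussian in (\ref{coh}). So
$$
 \N(\rho_0)\le cK,\qquad\|\partial_3\rho_0\|_1\le cK/\lambda,\qquad
 \|\rho_0-\rho_\Gamma^\lambda\|_\flat\le cb^{-1/2}K\le c\lambda^{-1/2}K .
$$
Let $\gamma$ be the average of the magnetic translates of $\gamma_0$ with weight
$G$. It has the same trace and kinetic energy, and its charge density is
$G*\rho_0$.

We apply in turn Proposition \ref{screen} with Lemma \ref{round}, then
(\ref{cont}), (\ref{homG}) and Corollary \ref{WI}. For
$\lambda\ge\lambda_0(\delta)$ they give a configuration $R$ with $|R|\le K$ and
$$
 \C(R,G*\rho_0)\le I(\rho_0)+c\delta K
 \le\lambda\int W(\rho_\Gamma(\cdot,s))\,\rd s+c\delta K .
$$
Missing nuclei are placed far away. To reach the trace $N$ we replace $\gamma$
by $(1-\e)\gamma+\gamma'$, where $0\le\gamma'\le\e$ lies in the lowest band and is
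spread so widely that its kinetic energy and its potential are at most $\e$.
Both changes cost arbitrarily little.

By Lieb's variational principle \cite{Li}, $E$ is at most the Hartree-Fock
energy of any operator between $0$ and $1$ with trace $N$. We drop the exchange
term, which is negative, and obtain
$$
 E\le\lambda\T(\Gamma)+\C(R,G*\rho_0)\le\lambda\,\E(K/\lambda)+c\delta K .
$$
This completes the proof of (\ref{goal}) and of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{limit}}\label{s:lim}

{\it Upper bound on $e_*$.} Let $d_R(x)$ be the distance to the nearest
nucleus. We have $\C(R,\rho)\ge-\int\rho/d_R$; see the end of Section
\ref{s:short}. If $|R|=\int\rho=n$ and $a>0$, pointwise minimization in $\rho$
gives
$$
 4\pi^2\!\int\rho^3+\C(R,\rho)\ge-an-\frac1{3\sqrt3\,\pi}\int(d_R^{-1}-a)_+^{3/2}
 \ge-n\Big(a+\frac{\pi}{12\sqrt3}\,a^{-3/2}\Big).
$$
With $a=0.55$ we get $4\pi^2\int\varrho^3+W(\varrho)\ge-0.921\int\varrho$. By
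(\ref{1d}), $e_*<0.93$.

{\it Lower bound on $e_*$.} Let $\varrho=\rho_0\one_{[0,\ell]^2}$ with a constant
$\rho_0>0$. Consider the body centered cubic lattice of density $\rho_0$. Put a
nucleus at the center of each Voronoi cell contained in the column, and cancel
the remaining background by the continuous part of a fractional configuration.
The cells have no charge, dipole or quadrupole moment, so their interactions
are summable. The energy per cell converges to the Madelung value
$-\zeta\rho_0^{1/3}$, $\zeta=1.4442\ldots$ (see \cite{LL}). Thus
$W(\varrho)\le-(\zeta+o(1))\rho_0^{4/3}\ell^2$ as $\ell\to\infty$.

For $y\in[0,\ell]^2$ take $\Gamma_y=\chi\,\one(|{-i\partial_s}|\le2\pi^2\rho_0)\,\chi$,
where the cutoff $0\le\chi\le1$ equals $1$ on a long interval, and take
$\Gamma_y=0$ otherwise. Using $W\le0$ at the two ends we find
$-e_*\le\frac43\pi^4\rho_0^2-\zeta\rho_0^{1/3}$. Optimizing over $\rho_0$ gives
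$e_*\ge\frac56\zeta^{6/5}(8\pi^4)^{-1/5}>0.34$.

{\it Large $\tau$.} Let $j$ be a positive integer. Apply Theorem \ref{main} with
$Z=1$, $\lambda=K/\tau$ and $K\to\infty$ to the inequality
$E(jK,1,B)\le jE(K,1,B)$. It gives $\E(j\tau)\le j\E(\tau)$. As $\E$ is
nonincreasing, $\E(\tau)/\tau$ converges to its infimum as $\tau\to\infty$.

{\it Small $\tau$.} If $\rho=\varrho\otimes\one_{[0,P]}$ and $m=\int\varrho$, then
$w*\rho\le Cm$. So $\C_w(R,\rho)\ge-Cm|R|$, and (\ref{A}) yields
$W(\varrho)\ge-c\delta\N(\varrho)-Cm^2$. Let $|\Gamma|\le\tau$ and $\F(\Gamma)\le0$.
By (\ref{apriori2}) and (\ref{1d}), $\N(\rho_\Gamma)\le c\tau$ and
$\int\rho_\Gamma(y,s)\,\rd y\le\|\partial_s\rho_\Gamma\|_1\le c\tau$ for almost all $s$.
Hence $0\ge\E(\tau)\ge-c\delta\tau-C\tau^2$. Since $\delta$ is arbitrary,
$\E(\tau)/\tau\to0$. \qed

\appendix
\section{Proof of the technical lemmas}

\subsection{Proof of Lemma \ref{round}}

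Replace $f$ by $n\ge\int f$ independent points with law $f/\int f$, each of
weight $n^{-1}\int f$. The expected energy decreases by $D_v(f)/n\ge0$, so we
may assume $f=0$. The rest is the ``pipage rounding'' of \cite{AS}. Since
$v\ge0$, the energy is concave along $(t_k+s,t_l-s)$. We can therefore make all
weights but one equal to $0$ or $1$, without changing $|\nu|$ or raising the
energy. The function $\C_v+a|\nu|$ is affine in the last weight, which we move
to the better endpoint. \qed

\subsection{Proof of Lemma \ref{short}}\label{s:short}

We use the electrostatic inequality of Lieb and Yau \cite{LY}, in the form
obtained from \cite[(12)]{LLS} by taking the free parameter there to be $1/2$.
For unit nuclei and any number of charges $-1/Z$, with real $Z\ge1$,
\begin{equation}\label{LY}
 V\ge-\Big(1+\sqrt{2/Z}+\frac1{2Z}\Big)\frac1Z\sum_i\frac1{d_R(x_i)}
 \ge-\frac3Z\sum_i\frac1{d_R(x_i)} ,
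\end{equation}
where $d_R$ is the distance to the nearest nucleus.

The density $h$ is an average of the functions $\beta_a$, so it is enough to
treat $h=\beta_a$. Then $v(x)=|x|^{-1}(1-\frac32t+\frac12t^3)\one_{t\le1}$ with
$t=|x|/a$. The last factor is the relative overlap of two balls of diameter $a$
at distance $|x|$. Hence $V_v=|\Omega|^{-1}\int V^{\Omega+z}\,\rd z$, where $\Omega$ is
such a ball and $V^{\Omega+z}$ is the Coulomb energy of the particles in
$\Omega+z$. This energy is nonnegative if the ball contains no nucleus.
Otherwise $d_R\le a$ in the ball, and (\ref{LY}) applies. Therefore
$V_v\ge-3Z^{-1}\sum_iU(x_i)$ with $U=d_R^{-1}\one_{d_R\le a}$. Since
$\int U^{5/2}\le8\pi Ka^{1/2}$, H\"older's inequality gives the claim for
$\langle\Psi,V_v\Psi\rangle$.

For a continuous background take $n$ independent points with law
$\rho/\int\rho$ and charge $-n^{-1}\int\rho$. The expectation of $V_v$ is at most
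$\C_v(R,\rho)$, which gives the claim for $\C_v$. The same argument with
$n\to\infty$ in the first inequality of (\ref{LY}) gives
$\C(R,\rho)\ge-\int\rho/d_R$. \qed

\subsection{Proof of Lemma \ref{exch}}

Let $p=\sum_{\rm spins}|\Psi|^2$ and let $\Ex$ denote expectation in this
probability density. Put $\rho_X=Z^{-1}\sum_i\delta_{x_i}$ and $\xi=\rho_X-\rho$.
Then
$$
 Z^{-2}\,\Ex\sum_{i<j}w(x_i-x_j)-D_w(\rho)=\Ex D_w(\xi)-\frac{w(0)K}{2Z}.
$$
We may assume that $\Ex D_w(\xi)\le w(0)K/2$, since otherwise there is nothing
to prove. We have to show that the charge fluctuations are almost as large as
those of independent particles. This will follow from the slow variation of
$p$ along the field. Writing $\partial_{i}$ for the derivative in the third
coordinate of $x_i$, we have
\begin{equation}\label{slow}
 \|\partial_3\rho\|_1\le\frac1Z\sum_i\|\partial_ip\|_1\le\frac2Z\sum_i\|\partial_i\Psi\|
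 \le\frac{2\sqrt{KT}}\lambda\le\frac{cK}\lambda .
\end{equation}

Choose a real even $\widehat\phi\in C_0^\infty(\{k_3\ne0\})$ with
$\widehat\phi^2\le\widehat w$ and $\|\phi\|_2^2\ge w(0)-\delta$. Then $\phi=\partial_3U$
for a real Schwartz function $U$. Let $F=\phi*\xi$ and
$\Phi(t)=\Lambda\tanh(t/\Lambda)$. We have
$$
 2\,\Ex D_w(\xi)\ge\Ex\int F^2\ge\Ex\int F\,\Phi(F).
$$
Write $F(z)=-Z^{-1}\sum_i\partial_i[U(z-x_i)]-(U*\partial_3\rho)(z)$ in the first
factor, and integrate by parts in $x_i$. The terms that contain $\partial_ip$ or
$\partial_3\rho$ are at most $C\Lambda K/\lambda$, by (\ref{slow}) and
$|\Phi|\le\Lambda$. Since $\partial_iF(z)=-Z^{-1}\partial_3^2U(z-x_i)$, the remaining
term is
$$
 -\frac1{Z^2}\sum_i\Ex\int(U\partial_3^2U)(z-x_i)\,\Phi'(F(z))\,\rd z .
$$
If $\Phi'$ is replaced by $1$, this equals $K\|\phi\|_2^2/Z$.

To estimate the error of this replacement let $\chi=1-\Phi'(F)$. Then
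$0\le\chi\le\min\{1,F^2/\Lambda^2\}$, so $\Ex\int\chi\le CK/\Lambda^2$. Choose
$\psi=C(1+x^2)^{-2}\ge|U\partial_3^2U|$. Its Fourier transform decays
exponentially, so $\Ex\|\psi*\xi\|_2^2\le C\,\Ex D_w(\xi)\le CK$. The error is at most
\begin{align*}
 \Ex\int(\psi*\rho_X)\,\chi
 &\le\big(\Ex\|\psi*\xi\|_2^2\big)^{1/2}\Big(\Ex\int\chi\Big)^{1/2}
 +C\|\rho\|_{5/3}\Big(\Ex\int\chi\Big)^{2/5}\\
 &\le CK\Lambda^{-4/5}
\end{align*}
for $\Lambda\ge1$. Altogether
$$
 2\,\Ex D_w(\xi)\ge\frac{w(0)K}Z-\big(\delta+C\Lambda^{-4/5}+C\Lambda/\lambda\big)K .
$$
We choose first $\Lambda$ and then $\lambda$ large. \qed

\end{document}
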